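# Explicit tensors of rank 5n − o(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit $n\times n\times n$ tensors with entries $0$ and $1$ whose rank is at least $5n-o(n)$ over every field. Over $\mathbb C$ the best previous bound was $3n-O(\log n)$, and exceeding $3n$ was an open problem. The main step is a lower bound of $4n-o(n)$ for an explicit tensor with only $n^{o(1)}$ slices of size $n\times n$. The same method gives three-way tensors whose rank is at least $7/2-o(1)$ times their border rank, improving Zuiddam's ratio $3-o(1)$.

## 1. Introduction

The rank $R(T)$ of a tensor is the least number of simple tensors with sum $T$. The border rank $\underline R(T)$ is the least $r$ such that $T$ is a limit of tensors of rank at most $r$. A family of tensors is *explicit* if it can be written down in time polynomial in its size.

### Previous results

A generic $n\times n\times n$ tensor has rank about $n^2/3$, but explicit lower bounds over $\mathbb C$ have stopped at $3n$.

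- Bläser [3] proved $(3-o(1))n$ for certain algebras, and Landsberg [12] proved $(3-o(1))q^2$ for $q\times q$ matrix multiplication.
- Alexeev, Forbes and Tsimerman [1] proved $3n-O(\log n)$ over every field.
- Lovitz [15] recently proved $3n-o(n)$ for border rank.
- Over $\mathbb F_2$, coding theory gives about $3.52n$ [5, 2].
- For tensors with few $n\times n$ slices, the bounds of [1, 7] approach $2n$.

Zuiddam [16], citing [4], calls it a major open problem to find explicit tensors of rank at least $(3+\varepsilon)n$. Whether one can exceed $3n$, even for rank, is also the first open question of [15].

The main question of [16] is how large $R(T)/\underline R(T)$ can be. For three-way tensors, Landsberg and Michałek [13] obtained ratios tending to $5/2$, and Zuiddam obtained $3-o(1)$.

### New results

**Theorem 1.** There are explicit $0/1$ tensors $M_n$ of format $n^{o(1)}\times n\times n$ and $T_n$ of format $n\times n\times n$ such that, over every field,
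$$R(M_n)\ge 4n-O\!\left(\frac{n}{\log\log n}\right),\qquad R(T_n)\ge 5n-O\!\left(\frac{n}{\log\log n}\right).$$

For $n=2^r$, the slices of $M_n$ span the same space as the operators on $r$ qubits that act on at most $r^{4/5}$ of them.

For fixed $j$, we can split each large factor of $M_{n^j}$ into $j$ factors. This gives explicit tensors in $(F^n)^{\otimes(2j+1)}$ of rank at least $(4-o(1))n^j$. The corresponding bound in [1] is $2n^j+n-O(\log n)$.

**Theorem 2.** There are tensors in $(\mathbb C^n)^{\otimes3}$ of border rank at most $(1+o(1))n$ and rank at least $(7/2-o(1))n$.

Theorem 1 bounds rank only, not border rank. The tensors of Theorem 2 involve a generic choice.

### The method

A Koszul flattening [14] of a tensor of rank $R$ factors through a space of dimension proportional to $R$. One usually shows that the flattening has large rank, which gives at most $R\ge 2n$.

We instead apply the flattening to slices of very *small* rank, so that it is almost zero. The two maps in the factorization then have almost orthogonal images. If both maps are almost injective, their dimensions add and the bound doubles.

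We deduce injectivity from an expansion property of the remaining slices. This property strengthens the dimension expansion that Dvir [7] used to prove $(2-\varepsilon)n$. The kernels involved are spaces of linear syzygies, as in Green's Koszul cohomology [10].

## 2. Preliminaries

Rank cannot increase under field extension, so we assume throughout that the field $F$ is algebraically closed. All vector spaces are finite-dimensional. We view tensors as trilinear forms. The rank is then the least number of rank-one bilinear forms whose span contains all the slices.

We use the standard substitution method (see [6, 1]).

**Lemma 3.** Let $T$ be a trilinear form on $(A'\oplus A'')\times B\times C$ such that $x\mapsto T(x,\cdot,\cdot)$ is injective on $A''$. Then for some linear map $\phi:A'\to A''$, the form $T(x+\phi(x),y,z)$ on $A'\times B\times C$ has rank at most $R(T)-\dim A''$.

*Proof.* In a shortest decomposition $\sum a_i\otimes b_i\otimes c_i$, some $\dim A''$ of the $a_i$ restrict to a basis of $(A'')^*$. Their common kernel is the graph of the required map $\phi$. ∎

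For subspaces $P,P'$ of a common space, write $P\subset_\tau P'$ if $\dim P/(P\cap P')\le\tau$.

Let $E,E'$ be spaces with a perfect pairing. A bilinear form $M$ on $Y\times Z$ extends to $(Y\otimes E)\times(Z\otimes E')$ by
$$M(y\otimes\omega,\,z\otimes\omega')=M(y,z)\langle\omega,\omega'\rangle .$$
For any subspace $L\subseteq E$, the spaces $Y\otimes L$ and $Z\otimes L^\perp$ are orthogonal. Our expansion property says that there are essentially no other orthogonal pairs.

**Definition.** A set $\mathcal M$ of bilinear forms on $Y\times Z$ is *$(k,\tau)$-mixing* if the following holds whenever $\dim E\le k$. If subspaces $P\subseteq Y\otimes E$ and $Q\subseteq Z\otimes E'$ are orthogonal for every $M\in\mathcal M$, then there is a subspace $L\subseteq E$ with
$$P\subset_\tau Y\otimes L,\qquad Q\subset_\tau Z\otimes L^\perp .$$

Mixing is preserved when the forms are restricted to subspaces of $Y$ and $Z$.

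**Definition.** An indexed family of vectors is *$(\tau,\kappa)$-spread* if every $\tau+1$ of its members span a space of dimension greater than $\kappa$.

**Lemma 4.** Let $(a_i)_{i\in I}$ be a finite family of linear forms on $V$, and let $\tau,\kappa$ be positive integers. There is a set $J\subseteq I$ such that:

- $X=\bigcap_{i\in J}\ker a_i$ has codimension at most $\kappa|I|/\tau$ in $V$;
- the restrictions $a_i|_X$ for $i\notin J$ are nonzero and $(\tau,\kappa)$-spread.

*Proof.* Start with $J=\emptyset$. While some $\tau+1$ forms indexed outside $J$ span at most $\kappa$ dimensions modulo the forms indexed by $J$, add their indices to $J$. This happens at most $|I|/\tau$ times. Finally, add every index whose form lies in the span of the forms indexed by $J$. ∎

## 3. The doubling theorem

**Theorem 5.** Let $s,\tau$ be positive integers, and put $k=2^s$ and $\kappa=4^kk^2$. Let $X,Y,Z$ be vector spaces with $\dim Y=\dim Z=n$. For $i$ in a finite set $\Gamma$, let $a_i\in X^*$, $b_i\in Y^*$ and $c_i\in Z^*$. Assume that:

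1. for every $x\in X$, the form $M(x)=\sum_i a_i(x)\,b_i\otimes c_i$ has rank at most $p$;
2. the family $(a_i)$ is $(\tau,\kappa)$-spread;
3. the span of the forms $b_i\otimes c_i$ contains a $(k,\tau)$-mixing set.

Then
$$|\Gamma|\ge\frac{4s}{s+1}\,n-sp-16k^2\tau .$$

*Proof.* Put $\Delta=4k^2\tau$. We may assume $n>\Delta$, since otherwise the bound is trivial.

Write $\Lambda^q=\Lambda^qF^s$, a space of dimension at most $k$. The wedge product pairs $\Lambda^q$ perfectly with $\Lambda^{s-q}$. Let $\Omega=X\otimes F^s$. For $x=(x_1,\dots,x_s)\in\Omega$, put
$$\xi_i=\xi_i(x)=(a_i(x_1),\dots,a_i(x_s))\in F^s .$$
For $0\le q\le s$, define
$$P_q(x)=\{y\in Y\otimes\Lambda^q:\ \xi_i\wedge b_i(y)=0\text{ for all }i\},$$
$$Q_q(x)=\{z\in Z\otimes\Lambda^q:\ \xi_i\wedge c_i(z)=0\text{ for all }i\}.$$
Here $b_i(y)$ and $c_i(z)$ lie in $\Lambda^q$. Recall that for $\xi\ne0$, we have $\xi\wedge\omega=0$ if and only if $\omega$ is divisible by $\xi$.

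**Step 1. For every $x$ and every $0\le q<s$,**
$$|\Gamma|\ge\frac{4s}{s+1}\,n-sp-\dim P_q(x)-\dim Q_{s-1-q}(x).\tag{1}$$

Let $\rho=\binom{s-1}{q}$. Consider the spaces
$$\bigoplus_{i:\,\xi_i\ne0}\Lambda^q(F^s/F\xi_i)\qquad\text{and}\qquad\bigoplus_{i:\,\xi_i\ne0}\Lambda^{s-1-q}(F^s/F\xi_i).$$
They have dimension at most $\rho|\Gamma|$ and are perfectly paired by $\sum_i\xi_i\wedge\omega_i\wedge\omega_i'$. The maps $y\mapsto(b_i(y))_i$ and $z\mapsto(c_i(z))_i$ into them have kernels $P_q(x)$ and $Q_{s-1-q}(x)$.

The pairing pulls back to the Koszul flattening
$$\Phi(y,z)=\sum_i\xi_i\wedge b_i(y)\wedge c_i(z).$$
Let $\epsilon_1,\dots,\epsilon_s$ be the standard basis of $F^s$. Then $\Phi$ is the sum over $j$ of the tensor product of $M(x_j)$ with the form $(\omega,\omega')\mapsto\epsilon_j\wedge\omega\wedge\omega'$, which has rank $\rho$. Hence $\operatorname{rank}\Phi\le sp\rho$. Sylvester's rank inequality gives
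$$sp\rho\ \ge\ n\binom sq-\dim P_q(x)+n\binom s{q+1}-\dim Q_{s-1-q}(x)-\rho|\Gamma| .$$
Dividing by $\rho$ and using $\frac s{s-q}+\frac s{q+1}\ge\frac{4s}{s+1}$ proves (1).

**Step 2. For generic $x$ and every $0\le q\le s$,**
$$\min\{\dim P_q(x),\ \dim Q_{s-q}(x)\}\le\Delta.\tag{2}$$

Fix $q$. For subspaces $L\subseteq\Lambda^q$ and $L'\subseteq\Lambda^{s-q}$, define
$$C(L,h)=\{x\in\Omega:\dim\big(P_q(x)\cap(Y\otimes L)\big)\ge h\},$$
$$C'(L',h)=\{x\in\Omega:\dim\big(Q_{s-q}(x)\cap(Z\otimes L')\big)\ge h\}.$$
These are closed cones, because they are defined by rank conditions on matrices linear in $x$.

Suppose (2) fails generically. By semicontinuity, both dimensions then exceed $\Delta$ for every $x$. Put
$$h_j=2k\tau(2k-j)+1,\qquad\kappa_j=(2^j-1)k^2 .$$
We prove the following for $j=0,\dots,2k$.

> $(*_j)$ There are $L,L'$ with $\dim L+\dim L'\le2k-j$ such that $C(L,h_j)$ and $C'(L',h_j)$ are nonempty and have dimension at least $\dim\Omega-\kappa_j$.

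This gives a contradiction, since $(*_{2k})$ forces $L=0$ and $C(0,1)$ is empty.

Statement $(*_0)$ holds with $L=\Lambda^q$ and $L'=\Lambda^{s-q}$. Assume $(*_j)$ with $j<2k$. Both $L$ and $L'$ are nonzero, since the cones are nonempty.

The group $GL_s$ acts on $\Omega$, and $C'(gL',h)=gC'(L',h)$. The representation $\Lambda^{s-q}$ is irreducible in every characteristic, because its weight spaces are lines permuted transitively by the permutation matrices. After replacing $L'$ by a translate, we may therefore assume
$$L\wedge L'\ne0.\tag{3}$$

Every irreducible component of a closed cone contains the origin. By the affine dimension theorem, $D=C(L,h_j)\cap C'(L',h_j)$ is thus nonempty, of dimension at least $\dim\Omega-2\kappa_j$.

By hypothesis 2, the set of $x$ at which more than $\tau$ of the $\xi_i$ vanish is a finite union of subspaces of codimension greater than $\kappa$. Since $\kappa>2\kappa_j$, removing this set from $D$ leaves a nonempty set $D^\circ$ of the same dimension as $D$.

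Fix $x\in D^\circ$, and let
$$P=\{y\in P_q(x)\cap(Y\otimes L):\ b_i(y)=0\text{ whenever }\xi_i=0\},$$
$$Q=Q_{s-q}(x)\cap(Z\otimes L').$$
Then $\dim P\ge h_j-k\tau$ and $\dim Q\ge h_j$.

For $y\in P$ and $z\in Q$, we have $b_i(y)\wedge c_i(z)=0$ for every $i$. Indeed, if $\xi_i=0$ then the first factor vanishes, and otherwise both factors are divisible by $\xi_i$. So $P$ and $Q$ are orthogonal for every form in the span of the $b_i\otimes c_i$.

By hypothesis 3, there is a subspace $K\subseteq\Lambda^q$ with $P\subset_\tau Y\otimes K$ and $Q\subset_\tau Z\otimes K^\perp$. Put $L_1=L\cap K$ and $L_1'=L'\cap K^\perp$. Since $(k+1)\tau\le2k\tau$,
$$x\in C(L_1,h_{j+1})\cap C'(L_1',h_{j+1}).\tag{4}$$
By (3), we cannot have both $L_1=L$ and $L_1'=L'$. Hence
$$\dim L_1+\dim L_1'\le2k-j-1.\tag{5}$$

The pairs of subspaces satisfying (5) form a finite union $\mathcal G$ of products of two Grassmannians, and $\dim\mathcal G\le k^2$. The triples $(x,L_1,L_1')$ satisfying (4) form a closed subset of $\Omega\times\mathcal G$ whose projection to $\Omega$ contains $D^\circ$. Some nonempty fibre of this subset over $\mathcal G$ therefore has dimension at least
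$$\dim\Omega-2\kappa_j-k^2=\dim\Omega-\kappa_{j+1}.$$
This proves $(*_{j+1})$, and hence (2).

**Step 3.** Take $x$ generic. Both $P_s(x)$ and $Q_s(x)$ have dimension $n>\Delta$. By (2), $\dim P_0(x)\le\Delta$.

Let $q$ be the largest index with $\dim P_q(x)\le\Delta$. Then $q<s$ and $\dim P_{q+1}(x)>\Delta$. By (2) again, $\dim Q_{s-1-q}(x)\le\Delta$. The theorem now follows from (1). ∎

## 4. Local operators and the proof of Theorem 1

Let $N=2^r$ and $H=(F^2)^{\otimes r}$. Index the standard basis of $H$ as $e_0,\dots,e_{N-1}$ by binary expansion, and let $\langle\cdot,\cdot\rangle$ be the standard bilinear form.

An *elementary $w$-local operator* acts as a $2\times2$ matrix unit on each of at most $w$ factors and as the identity on the rest. There are at most $(5r)^w$ such operators, all with entries $0$ and $1$. Let $\mathcal L_w$ be their span. It is closed under transposition, and the products $\mathcal L_v\mathcal L_w$ span $\mathcal L_{v+w}$. Operators act on $H\otimes E$ through $H$, and $\mathcal L_wP$ denotes the span of the images of a subspace $P$.

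We regard $\{0,\dots,N-1\}$ as the vertex set of the $r$-cube. Let $\partial S$ be the set of vertices outside $S$ that have a neighbour in $S$. We use the following standard consequence of Harper's vertex-isoperimetric theorem [11]. There is an absolute constant $C\ge1$ such that, with $\gamma=C\sqrt r$, every vertex set $S$ satisfies
$$\min(|S|,\,N-|S|)\le\gamma\,|\partial S|.\tag{6}$$

### 4.1 Almost invariant subspaces

The next proof passes to leading terms, an idea used for dimension expanders in [8, 9].

**Lemma 6.** Let $\dim E\le k$, let $W\subseteq H\otimes E$ be a subspace, and put $\delta=\dim\mathcal L_1W-\dim W$. If $3\gamma\delta<N$, then there is a subspace $L\subseteq E$ with
$$W\subset_{k\gamma\delta}H\otimes L\qquad\text{and}\qquad H\otimes L\subset_{k\gamma\delta}W .$$

*Proof.* Give $e_\alpha$ degree $\alpha$. Any integer grading of $E$ then induces a grading of $H\otimes E$. Let $\operatorname{in}W$ be the span of the top-degree components of the elements of $W$. It has the same dimension as $W$, and each of its nonzero homogeneous elements is such a top-degree component.

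Elementary $1$-local operators are homogeneous, so $\mathcal L_1\operatorname{in}W\subseteq\operatorname{in}(\mathcal L_1W)$. Thus, for every grading of $E$,
$$\dim(\mathcal L_1\operatorname{in}W)-\dim\operatorname{in}W\le\delta.\tag{7}$$

*Finding $L$.* First put all of $E$ in degree $0$, so that $\operatorname{in}W=\bigoplus_\alpha e_\alpha\otimes L_\alpha$. Call a vertex $\alpha$ bad if $L_{\alpha'}\not\subseteq L_\alpha$ for some neighbour $\alpha'$. By (7), at most $\delta$ vertices are bad. Delete them. The subspace $L_\alpha$ is constant on each connected component of what remains.

By (6), any union of components has size at most $\gamma\delta$ or at least $N-\gamma\delta$. If every component had size at most $\gamma\delta$, adding components one at a time would give a union of size in $(\gamma\delta,2\gamma\delta]$, which is impossible. So some component has size at least $N-\gamma\delta$. Let $L$ be the value of $L_\alpha$ on it. Then
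$$\dim W\ge(N-\gamma\delta)\dim L.\tag{8}$$

*Claim: if $\lambda\in E^*$ vanishes on $L$, then $\dim\lambda(W)\le\gamma\delta$.* Here $\lambda(W)\subseteq H$ is the contraction.

Assume $\lambda\ne0$, and choose $f\in E$ with $\lambda(f)=1$. The degree of a vector will mean the largest $\alpha$ such that $e_\alpha$ occurs in it, with $\deg0=-\infty$. For an integer $t\ge0$, let $S_t$ be the set of $\alpha$ for which $W$ contains an element
$$y\otimes f+y_0,\qquad y_0\in H\otimes\ker\lambda,\qquad\deg y=\alpha,\qquad\deg y_0\le\alpha+t .$$
If $\alpha\in S_0$ then $\lambda(L_\alpha)\ne0$, so $|S_0|\le\gamma\delta$. Also $|S_N|=\dim\lambda(W)$. It therefore suffices to show that $|S_{t-1}|\le\gamma\delta$ implies $|S_t|\le\gamma\delta$ for $t\ge1$.

Put $\ker\lambda$ in degree $0$ and $f$ in degree $t$, and let $W_t$ be the resulting space $\operatorname{in}W$. By definition,
$$\lambda(W_t)=\operatorname{span}\{e_\alpha:\alpha\in S_t\},\qquad W_t\cap(H\otimes f)=\operatorname{span}\{e_\alpha\otimes f:\alpha\in S_{t-1}\}.$$
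The first identity and (7) give $|\partial S_t|\le\delta$.

For $\alpha\in S_t$, the space $W_t$ contains a vector $e_\alpha\otimes f+e_{\alpha+t}\otimes\omega$ with $\omega\in\ker\lambda$. The second term is absent if $\alpha+t\ge N$. Otherwise $\alpha$ and $\alpha+t$ differ in some binary digit, so a $1$-local projection removes the second term and keeps the first. In either case $e_\alpha\otimes f\in\mathcal L_1W_t$.

The second identity and (7) now give
$$|S_t|\le|S_{t-1}|+\delta<N-\gamma\delta .$$
By (6), $|S_t|\le\gamma\delta$. This proves the claim.

By the claim, $W\cap(H\otimes L)$ has codimension at most $(\dim E-\dim L)\gamma\delta$ in $W$. Together with (8), this gives both assertions. ∎

**Corollary 7.** Let $\dim E\le k$ and $w>3\gamma k$, and put $\beta=k^2\gamma N/w$. For every subspace $P\subseteq H\otimes E$ there is a subspace $L\subseteq E$ with
$$P\subset_\beta H\otimes L\subset_\beta\mathcal L_wP .$$

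*Proof.* In the chain $P\subseteq\mathcal L_1P\subseteq\dots\subseteq\mathcal L_wP$, some step increases the dimension by at most $kN/w$. Apply Lemma 6 to the smaller space of that step. ∎

### 4.2 The tensor $M_n$

Let $r=\lceil\log_2n\rceil$, so that $n\le N<2n$. Let $d=\lfloor r^{4/5}\rfloor$ and $Y=Z=\operatorname{span}(e_0,\dots,e_{n-1})$.

**The slices of $M_n$ are the upper left $n\times n$ corners of the elementary $d$-local operators.** There are at most $(5r)^d=n^{o(1)}$ of them, and they can be listed in polynomial time.

**Parameters.** Assume that $n$ is large, and put
$$s=\Big\lfloor\frac{\log_2r}{30}\Big\rfloor,\quad k=2^s,\quad\kappa=4^kk^2,\quad w=\lceil r^{2/3}\rceil,\quad\beta=\frac{k^2\gamma N}{w},\quad\tau=\lceil2\beta\rceil .$$
Then $k\le r^{1/30}$ and $w>3\gamma k$. Moreover $N/w\le\beta=O(Nr^{-1/10})$.

Let $\pi\in\mathcal L_s$ project each of the first $s$ factors onto its first basis vector. Its rank is $p=N/k$, so $p>2\beta$.

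Let $v=2\lceil r^{3/4}\rceil$ and $m=2^{v/2}$. Let $\sigma$ act as a single nilpotent Jordan block on the product of the first $v$ factors, and as the identity on the rest. For any nonzero polynomial $\varphi$ of degree less than $m$, we have $\varphi(\sigma)\in\mathcal L_v$ and
$$k\dim\ker\varphi(\sigma)\le kmN/2^v\le\beta.\tag{9}$$

**Lemma 8.** For every such $\varphi$, the forms
$$(y,z)\mapsto\langle\pi uy,\ g\varphi(\sigma)z\rangle,\qquad u,g\in\mathcal L_w,$$
are a $(k,\tau)$-mixing set on $H\times H$, and hence on $Y\times Z$.

*Proof.* Let $P\subseteq H\otimes E$ and $Q\subseteq H\otimes E'$ be orthogonal for all these forms. Apply Corollary 7 to $P$ and to $\varphi(\sigma)Q$, obtaining $L\subseteq E$ and $L'\subseteq E'$.

Suppose that $\langle\omega,\omega'\rangle\ne0$ for some $\omega\in L$ and $\omega'\in L'$. The spaces
$$\{y:y\otimes\omega\in\mathcal L_wP\}\qquad\text{and}\qquad\{z:z\otimes\omega'\in\mathcal L_w\varphi(\sigma)Q\}$$
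have codimension at most $\beta$ in $H$. They are orthogonal for the form $\langle\pi y,z\rangle$. This forces $p\le2\beta$, a contradiction. Hence $L'\subseteq L^\perp$.

It follows that $\varphi(\sigma)$ maps the image of $Q$ in $H\otimes(E'/L^\perp)$ onto a space of dimension at most $\beta$. By (9), that image itself has dimension at most $2\beta$. So $Q\subset_\tau H\otimes L^\perp$, while $P\subset_\tau H\otimes L$ by the choice of $L$. ∎

**The lower bound for $M_n$.** Let $b_i\otimes c_i$, for $i\in I$, be a smallest family of rank-one forms whose span contains the slices of $M_n$. We may assume $|I|\le4n$.

Put $V=\mathcal L_w\otimes F[t]_{<m}$. Define a bilinear map $\mu$ from $\mathcal L_w\times V$ to forms on $Y\times Z$ by
$$\mu(u,\,g\otimes\varphi)(y,z)=\langle\pi uy,\ g\varphi(\sigma)z\rangle .$$
Every value $\mu(u,x)$ factors through $\pi u$, so it has rank at most $p$. Since $2w+s+v\le d$, every value also lies in the span of the slices. We can therefore write
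$$\mu(u,x)=\sum_{i\in I}a_i(u,x)\,b_i\otimes c_i$$
with each $a_i$ bilinear.

Choose $u_0\in\mathcal L_w$ generic. Then for every $J\subseteq I$, the dimension of $\operatorname{span}\{a_i(u,\cdot):i\in J\}$ attains its maximum at $u=u_0$.

Apply Lemma 4 to the forms $a_i(u_0,\cdot)$ on $V$. We obtain $J\subseteq I$ and a subspace $X\subseteq V$ of codimension at most $\kappa|I|/\tau\le2\kappa w$. Put $\Gamma=I\setminus J$. The forms $a_i(u_0,\cdot)|_X$ for $i\in\Gamma$ satisfy hypotheses 1 and 2 of Theorem 5.

It remains to verify hypothesis 3. By the choice of $u_0$, for *every* $u$ the forms $a_i(u,\cdot)$ with $i\in J$ span at most $2\kappa w$ dimensions. Consider the requirement
$$a_i(u,\,g\otimes\varphi)=0\qquad\text{for all }i\in J\text{ and all }u,g\in\mathcal L_w .$$
Letting $u$ and $g$ range over a basis, we see that it imposes at most
$$2\kappa w(\dim\mathcal L_w)^2=2^{O(r^{2/3}\log r)}<m$$
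linear conditions on $\varphi\in F[t]_{<m}$. So it has a nonzero solution $\varphi$. For this $\varphi$, the mixing set of Lemma 8 lies in the span of the $b_i\otimes c_i$ with $i\in\Gamma$.

Theorem 5 now gives
$$R(M_n)\ge|\Gamma|\ge\frac{4s}{s+1}\,n-\frac{sN}{2^s}-O(Nr^{-1/30})=4n-O\!\left(\frac n{\log\log n}\right).$$

### 4.3 The tensor $T_n$

Let $n'=n-\lceil\sqrt n\rceil$, and let $m'=n^{o(1)}$ be the number of slices of $M_{n'}$. Define $T_n$ as the direct sum of $M_{n'}$ and a tensor whose $n-m'$ slices are distinct matrix units of size $\lceil\sqrt n\rceil\times\lceil\sqrt n\rceil$. This is an explicit $0/1$ tensor of format $n\times n\times n$.

Apply Lemma 3 to the $n-m'$ new slices, and then set the new variables in the other two factors to zero. What remains is $M_{n'}$. Hence
$$R(T_n)\ge n-m'+R(M_{n'})\ge5n-O\!\left(\frac n{\log\log n}\right).$$
This proves Theorem 1. ∎

## 5. The gap between rank and border rank

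We now work over $\mathbb C$, with new notation. Let $m$ be even, $N=m^3$ and $h=N/2$. Let $H=\mathbb C^N$ be the space of functions on $[m]\times[m^2]$. Write $\langle f,g\rangle$ and $\langle f,g,g'\rangle$ for the sums of the pointwise products. We use the following subspaces of $H$.

- $U$ consists of the functions of the first coordinate, so $\dim U=m$.
- $V$ consists of the functions of the second coordinate, so $\dim V=m^2$.
- $D=\operatorname{span}(1,\chi)$, where $\chi$ is the indicator function of half of the points.
- $Y$ is a generic subspace of dimension $h$, and $Z=Y^\perp$.

### 5.1 A mixing set of small tensor rank

**Lemma 9.** For generic $Y$ and every $k\le m$, the forms $\langle u,y,z\rangle$ on $Y\times Z$, with $u\in U$, are a $(k,\,k^6N/\sqrt m)$-mixing set.

*Proof.* Fix $E$ with $\dim E\le k$, and put $\nu=k^2N^2/m$. There are finitely many choices of $k$ and $\dim E$, so it suffices to treat one. We first show the following.

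> For generic $Y$ and every orthogonal pair $P,Q$, the contraction map $\Psi:P\otimes Q\to Y\otimes Z$ has rank at most $\nu$.

Given such a pair, put $K=UP\subseteq H\otimes E$. We may enlarge the pair to
$$P=K\cap(Y\otimes E),\qquad Q=K^\perp\cap(Z\otimes E').\tag{10}$$
A $U$-stable subspace $K$ is a direct sum of $m$ subspaces of $\mathbb C^{N/m}\otimes E$. Such subspaces therefore form a variety of dimension at most $\nu$.

Fix $K$, and stratify the Grassmannian of subspaces $Y$ by the rank of the map $K\to(H/Y)\otimes E$. The kernel of this map is $P$, and the dual of its cokernel is $Q$, with $P,Q$ as in (10).

Along a family of maps of constant rank, the derivative induces the zero map from the kernel to the cokernel. So a tangent vector
$$\theta\in\operatorname{Hom}(Y,H/Y)=(Y\otimes Z)^*$$
to the stratum satisfies $\langle\theta P,Q\rangle=0$. In other words, $\theta$ annihilates the image of $\Psi$.

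For fixed $K$, the set of $Y$ with $\operatorname{rank}\Psi>\nu$ therefore has codimension greater than $\nu$. The set of such pairs $(Y,K)$ is constructible, and its dimension is smaller than that of the Grassmannian. A generic $Y$ thus belongs to no such pair, which proves the assertion.

Now take any orthogonal pair $P,Q$, and put $t=N/\sqrt m$. Start with $L=E$. While some nonzero $\lambda\in L^*$ satisfies $\dim\lambda(P\cap(Y\otimes L))\le t$, replace $L$ by $\ker\lambda$. At the end, $P_1=P\cap(Y\otimes L)$ has codimension at most $kt$ in $P$. If $L=0$, we are done.

Otherwise, choose a basis $\omega_1,\dots,\omega_l$ of $L$. Let $\phi_a:P_1\to Y$ be the coordinate maps, and let $\psi_a:Q\to Z$ be contraction with $\omega_a$. On $P_1\otimes Q$ we have $\Psi=\sum_a\phi_a\otimes\psi_a$. Every nontrivial linear combination of the $\phi_a$ has rank greater than $t$.

For $\alpha=1,\dots,\lfloor t/k^2\rfloor+1$ in turn, choose $y_{\alpha1},\dots,y_{\alpha l}\in P_1$ and $\eta_{\alpha1},\dots,\eta_{\alpha l}\in Y^*$ such that, for all $a,j,j'$,
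$$\eta_{\alpha'j'}(\phi_ay_{\alpha j})=0\quad(\alpha'<\alpha),\qquad\sum_{j}\eta_{\alpha j}(\phi_ay_{\alpha j})=\begin{cases}1,&a=1,\\0,&a\ne1.\end{cases}$$
The first condition confines the $y_{\alpha j}$ to a subspace of codimension at most $k^2(\alpha-1)\le t$. On that subspace the $\phi_a$ remain linearly independent. The dual of their span then has a basis of $l$ functionals of the form $\phi\mapsto\eta(\phi y)$, so the second condition can be met.

Consider the block matrix whose $(\alpha',\alpha)$ block is
$$\sum_j(\eta_{\alpha'j}\otimes1)\,\Psi(y_{\alpha j}\otimes\cdot\,):\ Q\to Z .$$
It is block triangular, with more than $t/k^2$ diagonal blocks, all equal to $\psi_1$. It is also a sum of $l\le k$ matrices that factor through $\Psi$. Hence
$$\operatorname{rank}\psi_1\le k^3\nu/t=k^5N/\sqrt m .$$
The same bound holds for every $\psi_a$. So $Q\cap(Z\otimes L^\perp)=\bigcap_a\ker\psi_a$ has codimension at most $k^6N/\sqrt m$ in $Q$. ∎

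### 5.2 Proof of Theorem 2

Choose complements $Y'$ of $Y$ and $Z'$ of $Z$ in $H$. The pairings on $Y\times Z'$ and $Y'\times Z$ are perfect. The three factors of our tensor are the following external direct sums, shown with their variables:
$$(t,u,v,x)\in\mathbb C\oplus U\oplus V\oplus H,$$
$$(y,y',f,d)\in Y\oplus Y'\oplus U\oplus D,$$
$$(z,z',g)\in Z\oplus Z'\oplus U .$$
Each has dimension $N+O(m^2)$. Define
$$T'=\langle u,y,z\rangle+\langle v,f,z\rangle+\langle v,y,g\rangle,$$
$$T=T'+t\langle y,z'\rangle+t\langle y',z\rangle+\langle x,d,z\rangle .$$

**Border rank.** Regard $t$ as a constant function. For $\varepsilon\ne0$, the form
$$\big\langle\,\varepsilon^{-1}t+u+\varepsilon v+\varepsilon^2x,\ \ y+\varepsilon y'+\varepsilon^{-1}f+\varepsilon^{-2}d,\ \ z+\varepsilon z'+\varepsilon^{-1}g\,\big\rangle$$
has rank at most $N$. Expand it into $48$ terms. Subtract every term containing at least two of $t,u,f,d,g$, and every term containing both $v$ and $d$. Each subtracted term has rank at most $2m^2$.

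The only remaining term with a negative power of $\varepsilon$ is $\varepsilon^{-1}t\langle y,z\rangle$, which vanishes because $Z=Y^\perp$. The remaining terms of order $\varepsilon^0$ sum to $T$. Hence
$$\underline R(T)\le N+O(m^2).$$

**Reduction to $T'$.** Suppose $\langle x,d,z\rangle=0$ for all $d$ and $z$. Then $x\chi$ and $x(1-\chi)$ lie in $Y$. A generic $Y$ meets the two corresponding $h$-dimensional coordinate subspaces trivially, so $x=0$.

We may therefore apply Lemma 3 to $x$, and then set $d=0$. Next apply Lemma 3 to $y'$ and to $z'$, using the two perfect pairings, and then set $t=0$. What remains is $T'$. Hence
$$R(T)\ge2N+R(T').\tag{11}$$

**The rank of $T'$.** Fix $s$, and put $k=2^s$, $\kappa=4^kk^2$ and $\tau=\lceil k^6N/\sqrt m\rceil$. We let $m\to\infty$.

Let $T'=\sum_{i\in I}a_i\otimes b_i\otimes c_i$ be a shortest decomposition. We may assume $|I|\le3h$, since otherwise (11) already gives $R(T)\ge7N/2$. Apply Lemma 4 to the forms $a_i|_V$. We obtain $J\subseteq I$ and a subspace $X\subseteq V$ of codimension $O(\sqrt m)$. Put $I'=I\setminus J$.

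The slices of $T'$ indexed by $V$ vanish on $Y\times Z$. Therefore
$$\sum_{i\in I'}a_i(v)\,b_i(y)\,c_i(z)=0\qquad(v\in X,\ y\in Y,\ z\in Z).\tag{12}$$

Suppose $y\in Y$ satisfies $b_i(y)=0$ for all $i\in I'$. Then $\langle v,y,g\rangle=0$ for all $v\in X$ and $g\in U$. The products $gv$ span a subspace of codimension $O(m^{3/2})$ in $H$. So the map $y\mapsto(b_i(y))_{i\in I'}$ has rank $h-o(N)$. The same holds for $z\mapsto(c_i(z))_{i\in I'}$.

Choose $v\in X$ with $a_i(v)\ne0$ for all $i\in I'$. By (12), the images of these two maps are orthogonal for a nondegenerate form on $\mathbb C^{I'}$. Hence
$$|I'|\ge2h-o(N).\tag{13}$$

Now let $\Gamma$ consist of $I'$ together with two copies of $J$, with the $b_i$ and $c_i$ restricted to $Y$ and $Z$. We define linear forms on $X\oplus\mathbb C^J$ as follows. An index $i\in I'$ receives $a_i|_X$. The two copies of $i\in J$ receive the $i$-th coordinate of $\mathbb C^J$ and its negative.

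We check the hypotheses of Theorem 5, with $\tau+2\kappa$ in place of $\tau$.

1. Hypothesis 1 holds with $p=0$, by (12).
2. Any $\tau+2\kappa+1$ indices include either $\tau+1$ elements of $I'$ or copies of $\kappa+1$ distinct elements of $J$. This gives hypothesis 2.
3. Hypothesis 3 follows from Lemma 9.

Theorem 5 gives
$$|I'|+2|J|\ge\frac{4s}{s+1}\,h-o(N).\tag{14}$$
Adding (13) and (14) yields $R(T')\ge\big(3-\frac2{s+1}\big)h-o(N)$. By (11),
$$R(T)\ge\Big(\frac72-\frac1{s+1}-o(1)\Big)N .$$

The tensor $T$ does not depend on $s$, so $R(T)\ge(7/2-o(1))N$. Given $n$, take the largest even $m$ for which all three factors have dimension at most $n$, and pad with zeros. Then $N=(1-o(1))n$, and Theorem 2 follows. ∎

**Remark.** The constant $4$ in Theorem 5 is optimal. The mixing set of Lemma 9 lies in the span of $2h$ rank-one forms. Taking each form twice, with opposite coordinate forms as above, satisfies the hypotheses with $|\Gamma|=4h$. Going beyond $5n$ therefore needs more than these three hypotheses.
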